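\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\maj}{\mathrm{maj}}
\newcommand{\Z}{\mathbb{Z}}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\title{Reconstruction of Graphs without Near-Twins}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The \emph{deck} of a graph is the multiset of its vertex-deleted subgraphs, each given up to isomorphism. Kelly and Ulam conjectured that every graph on at least three vertices is determined by its deck.

For decks of subsets under a group action there is a general counting argument, which Pebody showed to be nearly sharp on the hypercube. Applied directly to the deck of a graph it gives nothing, because there are too many permutations of the vertices.

We make the argument work by fixing a carefully chosen set of vertices. We show that there is an absolute constant $K$ for which the conjecture holds for every $n$-vertex graph in which any two neighbourhoods differ in at least $K$ places and which has at most $2^{\sqrt n}$ automorphisms. In particular, a graph is reconstructible if no change of fewer than $K$ edges gives it a non-trivial automorphism.
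\end{abstract}

\section{Introduction and Definitions}
Given a finite simple graph $G$, a \emph{card} of $G$ is a subgraph $G-v$, taken up to isomorphism, and the \emph{deck} is the multiset of all cards. Say that $G$ is \emph{reconstructible} if every graph with the same deck is isomorphic to $G$. The Reconstruction Conjecture of Kelly and Ulam (see \cite{Kelly,Bondy}) is that all graphs on at least three vertices are reconstructible.

Say that a vertex $z$ \emph{distinguishes} two other vertices if it is adjacent to exactly one of them. Say that $G$ is \emph{$K$-separated} if every pair of vertices is distinguished by at least $K$ vertices. Following Erd\H{o}s and R\'enyi \cite{ER}, the \emph{asymmetry} of $G$ is the least number of edges that must be added or deleted to obtain a graph with a non-trivial automorphism.

The conjecture is the model for the theory of reconstruction under a group $\Gamma$. The basic result there, due to Alon, Caro, Krasikov and Roditty \cite{ACKR}, is that a set is determined by its subsets of size about $\log_2|\Gamma|$. This extends the work of Lov\'asz \cite{Lovasz}, M\"uller \cite{Muller77} and Nash-Williams \cite{NW} on edge reconstruction. Pebody \cite{Pebody} found the exact answer for $\Z_2^n$ acting on itself, and it is within $O(\log n)$ of this bound.

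The principle behind the bound is that if two different objects agree on all pieces of size less than $k$, then there are about $2^k$ ways, at least, of placing one on the other. For the deck of a graph, this sets $2^n$ against $n!$ placements. Progress on the conjecture has therefore come mostly from other directions. It is known for structured classes such as trees, regular graphs and disconnected graphs \cite{Bondy}. It is also known for almost all graphs, by work of M\"uller \cite{Muller76} and Bollob\'as \cite{Bollobas}, which uses the fact that very large subgraphs of a random graph embed in it in only one way. In the other direction, Ivanov \cite{Ivanov} has recently shown that non-isomorphic graphs can share any fraction less than one of their cards.

In this paper we prove the following. It makes no assumption on density, connectivity or the uniqueness of subgraphs.

\begin{thm}\label{T:main}
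There is a constant $K$ such that every $K$-separated graph on $n\ge3$ vertices with at most $2^{\sqrt n}$ automorphisms is reconstructible.
\end{thm}

In particular, every graph whose asymmetry exceeds an absolute constant is reconstructible. For comparison, a random graph has asymmetry about $n/2$ \cite{ER}. The theorem does not settle the conjecture, since it says nothing about graphs with two nearly equal neighbourhoods or with very many automorphisms. The constant is effective, but we have not tried to make it small.

Several ideas are borrowed. Lemma~\ref{L:rank} is a form of the lemma of Nash-Williams \cite{NW}, proved by the method of partial derivatives \cite{NisanWigderson}. Counting placements one vertex at a time is familiar from edge reconstruction, as in Pyber \cite{Pyber}. Fixing vertices until every neighbourhood is nearly a union of classes is Zemlyachenko's device from graph isomorphism \cite{Babai,ZKT}. The random choice in Theorem~\ref{T:singletons} is the Occam's razor argument of \cite{BEHW}.

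In Section~\ref{S:counting} we set up the counting. In Section~\ref{S:singletons} we show that, in a counterexample, a cheap set of fixed vertices cannot single out many other vertices. In Sections~\ref{S:optimal} and~\ref{S:structure} we deduce that an optimal set of fixed vertices leaves many small independent pieces, and in Section~\ref{S:pieces} we show that this is also impossible.

Logarithms are to base 2, and implied constants are absolute. We set $\lambda=10^5$, let $y_0$ be a sufficiently large power of 2, and let $K$ be sufficiently large in terms of $y_0$. Until the end of the proof, $G$ and $H$ are non-isomorphic graphs on $n\ge 3$ vertices with the same deck, and $G$ is $(K+1)$-separated with at most $2^{\sqrt n}$ automorphisms. Every card of $H$ is a card of $G$, so $H$ is $K$-separated. We aim for a contradiction.

\section{Counting Placements}\label{S:counting}
A \emph{pattern} on a finite set $A$ is a condition on maps from $A$ to the vertices of a graph, which depends only on which points have equal images and which have adjacent images. A \emph{placement} is a map into $G$ or $H$ satisfying the condition. Its \emph{sign} is $+1$ if it maps into $G$ and $-1$ if it maps into $H$.

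\begin{lem}\label{L:kelly}
For any pattern, the signs of the non-surjective placements sum to $0$.
\end{lem}

\begin{proof}
Sort the placements by which points are identified and by the graph induced on the image. This expresses their number as a sum of numbers of induced embeddings of graphs with fewer than $n$ vertices. By Kelly's lemma \cite{Kelly}, these numbers are determined by the deck.
\end{proof}

Order the vectors of non-negative integers of a given length first by their sum and then lexicographically.

\begin{lem}\label{L:rank}
Let $\Omega$ be a finite set, let $\sigma:\Omega\to\{\pm1\}$ and $f:\Omega\to\Z^k$, and write
\[\Lambda(\beta)=\sum_{\phi\in\Omega}\sigma(\phi)\prod_if_i(\phi)^{\beta_i}.\]
Suppose that $\Lambda(\beta)\ne0$. Let $\Gamma$ be a set of vectors $\gamma$ with $0\le\gamma_i\le\beta_i$ for all $i$, such that $\Lambda(\beta+\gamma-\gamma')=0$ whenever $\gamma,\gamma'\in\Gamma$ and $\gamma$ precedes $\gamma'$. Then $f$ takes at least $|\Gamma|$ values.

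In particular, if $\beta$ is the first vector with $\Lambda(\beta)\ne0$ and it has $j$ non-zero entries, then $f$ takes at least $2^j$ values.
\end{lem}

\begin{proof}
The matrix $(\Lambda(\gamma+(\beta-\gamma')))_{\gamma,\gamma'\in\Gamma}$ is triangular with non-zero diagonal. It is also a sum of matrices of rank at most one, one for each value of $f$. For the last statement, note that $\beta+\gamma-\gamma'$ precedes $\beta$ whenever $\gamma$ precedes $\gamma'$.
\end{proof}

A \emph{pinning} of a graph $X$ is a sequence $U=(u_1,\ldots,u_r)$ of distinct vertices, called \emph{pins}. It divides the vertices into \emph{classes}: each pin forms a class by itself, and the other vertices are sorted by their neighbourhoods in $U$. Let $s_i$ be the size of the class of $u_i$ in the pinning $(u_1,\ldots,u_{i-1})$. The \emph{cost} of $U$ is
\[c(U)=\sum_{i=1}^r(1+\log s_i).\]

Given a pinning $U$ of $X\in\{G,H\}$, let $\Psi_w$ be the set of maps $\psi$ from $U$ into $G$ or $H$ with the following property: $\psi$ extends to an injection, defined on all but at most $w$ vertices of $X$, which preserves adjacency and non-adjacency for all pairs containing a pin.

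\begin{lem}\label{L:count}
If $c(U)\le c$ and $c>0$, then $\log|\Psi_w|\le1+2c+c\log(1+2w/c)$.
\end{lem}

\begin{proof}
Fix the target graph. Choose the images of $u_1,u_2,\ldots$ in turn, each uniformly at random among the unused vertices with the correct adjacencies to the earlier images. It is enough to show that each $\psi\in\Psi_w$ arises with probability at least $2^{-2c}(1+2w/c)^{-c}$.

Fix an extension of $\psi$, and call the vertices outside its image \emph{spare}. At step $i$ there are at most $s_i+e_i$ choices, where $e_i$ is the number of spare choices. If the same spare vertex is a choice at steps $i<i'$, then the class of $u_{i'}$ at step $i'$ is strictly contained in that of $u_i$ at step $i$, so $s_{i'}<s_i$. Hence $\sum_ie_i/s_i^2\le2w$. By concavity,
\[\sum_i\log(s_i+e_i)\le\sum_i2\log s_i+\sum_i\log(1+e_i/s_i^2)\le2c+c\log(1+2w/c),\]
where we have used that $r\le c$ and that $x\log(1+2w/x)$ is non-decreasing in $x$.
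\end{proof}

\section{Singleton Classes}\label{S:singletons}
Our first use of Lemma~\ref{L:rank} gains about one bit from each vertex that is alone in its class.

\begin{thm}\label{T:singletons}
Let $U$ be a pinning of $X\in\{G,H\}$ of cost $c$. Let $W_0$ be a set of $p$ unpinned vertices, each of which forms a class by itself and is adjacent to all or none of every other class. Then $p\le1000c$.
\end{thm}

\begin{proof}
Suppose that $p>1000c$. Then $U$ is not empty, so $c\ge1$. By Lemma~\ref{L:count}, $|\Psi_p|\le2^E$, where $E=1+p/50$. Write $V=V(X)$.

First consider the bijections $\phi$ from $V$ to $G$ or $H$ which preserve adjacency and non-adjacency inside $V\setminus W_0$ and between $U$ and $W_0$. We list some further conditions on $\phi$:
\begin{itemize}
\item for each pair in $W_0$, that $\phi$ preserves the adjacency or non-adjacency of the pair;
\item for each $w\in W_0$, that $\phi$ preserves all adjacencies and non-adjacencies between $w$ and $V\setminus W_0$.
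\end{itemize}
The image of each class is determined by $\phi|_U$. By the hypothesis on $W_0$, whether a given condition holds therefore depends only on $\phi|_U\in\Psi_p$.

The bijections satisfying all the conditions are the isomorphisms. Their signs have non-zero sum, as $G\not\cong H$. Apply Lemma~\ref{L:rank} to the indicator functions of the conditions. We obtain a set $I$ of at most $E$ conditions such that the signs of the bijections satisfying $I$ have non-zero sum. Let $W_1$ be the set of vertices of $W_0$ not involved in any condition of $I$, so that $|W_1|\ge p-2E$.

For $\psi\in\Psi_p$ and $w\in W_1$, let $f_w(\psi)$ be the number of vertices outside $\psi(U)$ whose neighbourhood in $\psi(U)$ corresponds to that of $w$ in $U$. Let $M(\psi)=\{w\in W_1:f_w(\psi)=0\}$. A uniformly random subset $W$ of $W_1$ contains $M(\psi)$ with probability $2^{-|M(\psi)|}$. So we can choose $W$ with $|W|\ge|W_1|/2$ such that
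\begin{equation}\label{E:occam}
M(\psi)\subseteq W\text{ implies }|M(\psi)|\le E+2\qquad\text{for all }\psi\in\Psi_p.
\end{equation}

Now let $\Omega$ be the set of injections $\phi$ from $V\setminus W$ to $G$ or $H$ which preserve adjacency and non-adjacency inside $V\setminus W_0$ and between $U$ and $W_0\setminus W$, and which satisfy $I$. Define $\Lambda$ using their signs and the functions $f_w(\phi|_U)$ for $w\in W$. Then $\Lambda(\beta)$ is the signed number of placements of a pattern on $n-|W|+\sum_w\beta_w$ points. It vanishes when $\sum_w\beta_w<|W|$, by Lemma~\ref{L:kelly}. It does not vanish at the all-ones vector, by the choice of $I$.

Hence the first $\beta$ with $\Lambda(\beta)\ne0$ has sum $|W|$, and by Lemma~\ref{L:kelly} its pattern has a bijective placement. The restriction $\psi$ of this placement to $U$ has $M(\psi)=\{w\in W:\beta_w=0\}$. By \eqref{E:occam}, $\beta$ has at least $|W|-E-2$ non-zero entries, so Lemma~\ref{L:rank} gives $|W|-E-2\le E$. As $|W|\ge p/2-E$, we get $p\le6E+4$, which is false for $p>1000$.
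\end{proof}

\section{Optimal Pinnings}\label{S:optimal}
Given a pinning, a vertex $z$ and a class $a$, let $\maj_z(a)$ be 1 if $z$ is adjacent to more than half of $a\setminus\{z\}$, and 0 otherwise. Say that $z$ \emph{points to} a vertex $v\ne z$ of $a$ if the adjacency of $z$ and $v$, read as 0 or 1, differs from $\maj_z(a)$. Write $D(z)$ for the set of vertices to which $z$ points. Note that a vertex distinguishing two members of a class points to exactly one of them.

The \emph{value} of the pinning is $\Phi=\sum_a\sqrt{|a|}$, summed over the classes. Refining a partition cannot decrease this sum.

\begin{lem}\label{L:gain}
Extending a pinning by a sequence that contains $z$ increases its value by at least $\frac12\sqrt{|D(z)|}$.
\end{lem}

\begin{proof}
In each class $a$, the $k_a=|D(z)\cap a|$ vertices to which $z$ points are separated from the rest. Since $k_a\le|a|/2$, we have $\sqrt{k_a}+\sqrt{|a|-k_a}-\sqrt{|a|}\ge\frac12\sqrt{k_a}$. Now sum over $a$.
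\end{proof}

Call a pinning $U$ of $X\in\{G,H\}$ \emph{optimal} if it maximises $\Phi-\lambda c$ among all pinnings of both graphs. Fix such a pinning. Comparison with the empty pinning gives $\Phi\ge\sqrt n+\lambda c$.

Let $N_j$ be the number of classes with size in $[2^j,2^{j+1})$. Put
\[m=\max_jN_j2^{3j/4},\]
and let $y=2^j$ for an index $j$ attaining the maximum. By summing geometric series, we see that there are at most $3m2^{-3j/4}$ classes of size at least $2^j$, for every $j$, and that
\begin{equation}\label{E:m}
\sqrt n+\lambda c\le\sum_a\sqrt{|a|}\le9m.
\end{equation}
In particular, any fixed power of $1+\log|a|$ has sum $O(m)$ over the classes.

If $z$ can be pinned by an extension of additional cost $\pi$, then Lemma~\ref{L:gain} and optimality give
\begin{equation}\label{E:price}
|D(z)|\le4\lambda^2\pi^2.
\end{equation}
A vertex $z$ of a class $a$ can be pinned at cost at most $1+\log|a|$. After that, any vertex of $D(z)$ can be pinned at cost at most $1+\log|D(z)|$. So there is a function $d(s)=C(1+\log s)^2$, with $C$ absolute, for which the following holds:
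\begin{equation}\label{E:d}
\parbox{0.85\textwidth}{if $v$ lies in a class $a$, or is pointed to by a vertex of $a$, then $|D(v)|\le d(|a|)$, and $v$ can be pinned at additional cost at most $d(|a|)$.}
\end{equation}

We now use separation for the first time.

\begin{lem}\label{L:pairs}
There are at most $m/y_0$ disjoint pairs $\{v,v'\}$ such that $v$ and $v'$ lie in the same class and $|D(v)|,|D(v')|\le d(y_0)$.
\end{lem}

\begin{proof}
Write $\Delta=d(y_0)$. Choose $y_1\ge4\Delta+4$, depending only on $y_0$, so large that $\sum_{|b|\ge y_1}2d(|b|)\le m/(2y_0)$, where the sum is over classes.

Suppose a pair is distinguished by a vertex outside $D(v)\cup D(v')$ that lies in a class $b$ with $|b|\ge y_1$. Then $\maj_v(b)\ne\maj_{v'}(b)$, so at least half of $b$ distinguishes the pair. Each vertex of $b$ distinguishes at most $d(|b|)$ of the pairs, so $b$ accounts for at most $2d(|b|)$ pairs. In total there are at most $m/(2y_0)$ pairs of this kind.

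Every other pair is distinguished by at least $K-2\Delta$ vertices in classes of size less than $y_1$. There are at most $3my_1$ such vertices, and each distinguishes at most $d(y_1)$ pairs. For large $K$ this allows at most $m/(2y_0)$ further pairs.
\end{proof}

\begin{cor}\label{C:large}
We have $y\ge y_0$.
\end{cor}

\begin{proof}
By Lemma~\ref{L:pairs}, at most $m/y_0$ classes have size in $[2,y_0)$. There are $my^{-3/4}$ classes with size in $[y,2y)$, so either $y\ge y_0$ or $y=1$. Suppose that $y=1$, so that there are $m$ singleton classes.

Let $Z$ be the union of the sets $D(w)$ over all vertices $w$ in singleton classes. Each $v\in Z$ lies in a non-singleton class and has $|D(v)|\le d(1)$. Pair off the vertices of $Z$ within each class. Lemma~\ref{L:pairs} gives
\[|Z|\le\frac{2m}{y_0}+\Bigl(\frac m{y_0}+3my_0^{-3/4}\Bigr)\le6my_0^{-3/4},\]
where the bracket bounds the number of non-singleton classes.

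Extend the pinning so that all of $Z$ is pinned. By \eqref{E:d} this costs at most $d(1)|Z|$. By \eqref{E:m} the new pinning has cost at most $m/5000$, and so it has at most $m/5000$ pins. At least $m/2$ of the old singletons are therefore still unpinned, and each is now adjacent to all or none of every other class. This contradicts Theorem~\ref{T:singletons}.
\end{proof}

\section{Structure of an Optimal Pinning}\label{S:structure}
For this section, classes and the sets $D(z)$ refer to a fixed optimal pinning. We use the inequality $y\ge y_0$ freely.

Say that $v$ is an \emph{outlier for} a class $b$ if at least $|b|/10$ vertices of $b$ point to $v$. By \eqref{E:d} there are at most $10d(|b|)$ outliers for $b$. Call a class $a$ \emph{regular} if $|a|\ge\sqrt y$ and $|D(z)\cap a|\le|a|/10$ for all $z$. Call a vertex \emph{normal} if it lies in a regular class, is not an outlier for any class, and has at least $K/2$ vertices pointing to it.

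\begin{lem}\label{L:abnormal}
The sum of $1+|D(z)|$ over all vertices $z$ that are not normal is at most $my^{1/7}$. Those of them that lie in regular classes can all be pinned at total cost $O(m)$.
\end{lem}

\begin{proof}
By separation, each class has at most one vertex to which fewer than $K/2$ vertices point. By \eqref{E:d}, these vertices and the outliers together contribute $\sum_bO(d(|b|)^2)=O(m)$ to the sum, and they can be pinned at cost $O(m)$.

Classes of size less than $\sqrt y$ contain $O(my^{1/8})$ vertices in all. They contribute $O(my^{1/8}d(y))$.

Finally, suppose that $|a|\ge\sqrt y$ and $|D(z)\cap a|>|a|/10$ for some $z$ in a class $b$. Then $d(|b|)>|a|/10$, which forces $|b|\ge2|a|d(|a|)$. No vertex of $a$ points to $z$, since otherwise $|D(z)|\le d(|a|)<|a|/10$. Hence every vertex of $b$ to which no vertex of $a$ points has the same neighbours in $a$ as $z$ does. Such vertices make up at least half of $b$, so all of $D(z)\cap a$ consists of outliers for $b$.

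The classes $a$ associated with a given $b$ in this way therefore have total size at most $100d(|b|)$. They contribute $O(\sqrt{|b|})$, and this sums to $O(m)$.
\end{proof}

For regular classes $a$ and $b$, possibly equal, let $B(a,b)$ be 1 if more than half of the ordered pairs in $a\times b$ are edges, and 0 otherwise. Thus $B$ is symmetric.

\begin{lem}\label{L:symmetric}
If $v\in a$ is normal and $b$ is regular, then $\maj_v(b)=B(a,b)$. Moreover, $\maj_z(a)=B(a,b)$ for all but at most $|b|/4$ vertices $z\in b$.
\end{lem}

\begin{proof}
The vertex $v$ points to at most $|b|/10$ vertices of $b$, and at most $|b|/10$ vertices of $b$ point to $v$. Every other $z\in b\setminus\{v\}$ has $\maj_z(a)=\maj_v(b)$, and its adjacency takes this value on all but at most $|a|/10+1$ vertices of $a$. So more than half of the pairs in $a\times b$ take the value $\maj_v(b)$.
\end{proof}

It follows that pointing is symmetric on the normal vertices: $v\in a$ and $z\in b$ point to each other exactly when their adjacency differs from $B(a,b)$. Let $R$ be the resulting graph on the normal vertices.

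Put $\ell=y^{0.01}$ and $\kappa=\lceil y^{0.03}\rceil$. For each vertex $z$ that is not normal, mark the vertices of $D(z)$. Mark also $\kappa$ of the vertices that point to $z$, or all of them if there are fewer. By Lemma~\ref{L:abnormal}, at most $my^{0.18}$ vertices are marked. Only normal vertices point to an unmarked normal vertex, so such a vertex has degree at least $K/2$ in $R$.

A \emph{piece} is a component of $R$ with at most $\ell$ vertices, none of them marked.

\begin{thm}\label{T:pieces}
There are at least $\frac12my^{0.24}$ pieces.
\end{thm}

\begin{proof}
Let $Y$ be the set of normal vertices in classes with size in $[y,2y)$, so that $|Y|\ge my^{1/4}-my^{1/7}$. Paths, degrees and neighbourhoods are taken in $R$. For a path $z_0,\ldots,z_L$, write $d_i$ for the degree of $z_i$.

Put $\omega=y^{0.005}$. Call the path \emph{light} if $z_0\in Y$, the vertices $z_0,\ldots,z_{L-1}$ are unmarked, and $d_0\cdots d_{L-1}\le\omega$. A light path has $L\le\log\omega$. Pin its vertices in order and apply \eqref{E:price} inductively. Each step after the first costs $O(\log\log y)$, so the total cost stays below $\log^2y$, even after one further step. Hence every vertex on or adjacent to a light path has degree at most $\log^5y$.

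Call a light path \emph{critical} if it is a shortest path between its ends, $z_L$ is unmarked, and $d_0\cdots d_L>\omega$. We claim that any family of critical paths with disjoint closed neighbourhoods has $O(m)$ members.

To see this, first pin every vertex of a regular class that is not normal, at cost $O(m)$. Then pin the vertices of each path in order. Once $z_i$ is pinned, the class of $z_{i+1}$ has at most $d_i$ vertices. So a path with $Q=\sum_{i=0}^L\log d_i>\log\omega$ costs at most
\[2+\log y+2Q\le300Q.\]

On each path, select the vertices $z_i$ with $i$ in the residue class modulo 3 for which $\sum\sqrt{d_i}$ is largest. The neighbourhoods of the selected vertices are pairwise disjoint. They meet a regular class $a$ in sets of sizes $k_1,k_2,\ldots$, each at most $|a|/10$. The new pins separate these sets from each other and from the rest of $a$. The value of $a$ therefore increases by at least
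\[\sum_j\sqrt{k_j}-\sum_j\frac{k_j}{\sqrt{|a|}}\ge\frac12\sum_j\sqrt{k_j}.\]
Summing over $a$, each path accounts for an increase of at least $\frac16\sum_{i=0}^L\sqrt{d_i}$. Every $d_i$ is at least $K/2$, so this is at least $(300\lambda+1)Q$. Each path thus raises $\Phi-\lambda c$ by at least 1, and the claim follows from optimality.

Take a maximal such family. Let $\Sigma$ consist of the closed neighbourhoods of its paths together with the marked vertices, so that $|\Sigma|\le2my^{0.18}$. Call $z_0\in Y$ \emph{lost} if some light path from $z_0$ ends in or next to $\Sigma$.

We will use the following fact, which is seen by considering the simple random walk. There are at most $P$ walks of a given length from a given vertex for which the product of the degrees, omitting the last vertex, is at most $P$. Applying this to reversed light paths, we find that each vertex of $\Sigma$ is responsible for at most $\omega\log^{12}y$ lost vertices. So at most $my^{0.19}$ vertices are lost.

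Suppose that $z_0\in Y$ is not lost. We show that every shortest path from $z_0$ is light and has an unmarked end. If not, take a counterexample of least length. Either it is light and ends at a marked vertex, or deleting its last vertex leaves a critical path. The closed neighbourhood of a critical path meets $\Sigma$, by maximality. In both cases $z_0$ is lost, a contradiction.

The component of $z_0$ therefore has no marked vertex, and by the fact above it has at most $\omega(1+\log\omega)\le\ell$ vertices. So at least $\frac12my^{1/4}$ vertices lie in pieces, and the theorem follows.
\end{proof}

\section{Rearranging the Pieces}\label{S:pieces}
We would like to apply Lemma~\ref{L:rank} to the numbers of copies of the pieces. A product of such numbers does not specify the edges between different pieces, so we first make a choice that forces these edges.

The cost and value of a pinning depend only on the graph induced on the pins and on the multiset of neighbourhoods in $U$ of the other vertices. Call any pinning of $G$ or $H$ with the same data a \emph{copy} of our optimal pinning. Every copy is optimal and has the same $m$ and $y$, and we identify the classes of different copies by their neighbourhoods in $U$. Among all copies, choose $(X,U)$ to maximise
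\[S=\sum_v\min\bigl(\kappa,\,|\{z:v\in D(z)\}|\bigr).\]
We apply Section~\ref{S:structure} to this copy.

\begin{lem}\label{L:select}
There is a family of $t=\lceil my^{1/8}\rceil$ pieces, all with the same number of vertices and the same number $e$ of edges of $R$, which together cover at most a tenth of each class.
\end{lem}

\begin{proof}
Choose each piece independently with probability $\eta=y^{-0.02}$. Then discard every chosen piece that meets a class of which more than a tenth is covered.

Given that a piece is chosen, each class $a$ that it meets has expected covered part at most $\eta|a|+\ell\le2\eta|a|$. By Markov's inequality, the piece is discarded with probability at most $20\eta\ell\le\frac12$. By Theorem~\ref{T:pieces}, some outcome leaves at least $\frac14my^{0.22}$ pieces. There are at most $\ell^3$ possibilities for the numbers of vertices and edges, and $\frac14my^{0.19}\ge t$.
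\end{proof}

Fix such a family. Call the vertices of its pieces \emph{loose} and all other vertices \emph{fixed}. The \emph{type} of a piece is the graph it induces in $X$, with each vertex labelled by its class, up to isomorphism. We consider only the types that occur in our family, and let $\alpha$ be the vector of their multiplicities. The \emph{content} of a vector $\beta$ of multiplicities records how many vertices it has in each class.

Let $\beta$ have the same content as $\alpha$. Then $\beta$ also has sum $t$. A \emph{completion} of $\beta$ is a graph obtained from the fixed part of $X$ by adding $\beta_\tau$ disjoint copies of each type $\tau$. We again call these copies pieces and their vertices loose. Each loose vertex is joined to $U$ according to its label, and all adjacencies not yet specified are arbitrary.

The completion is \emph{standard} if both of the following hold, where $\maj$ and $B$ are computed in $X$:
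\begin{itemize}
\item a loose vertex of class $a$ is adjacent to a fixed vertex $z$ exactly when $\maj_z(a)=1$;
\item loose vertices of classes $a$ and $b$ in different pieces are adjacent exactly when $B(a,b)=1$.
\end{itemize}
Write $F_\beta$ for the standard completion. In $X$, every vertex pointing to a piece lies in that piece, so $X=F_\alpha$.

\begin{lem}\label{L:standard}
Any completion $F$ that is isomorphic to $G$ or $H$ is standard.
\end{lem}

\begin{proof}
The pinning $(F,U)$ is a copy of $(X,U)$, so $S(F)\le S(X)$. We compare the contributions to the two sums.

Every class containing loose vertices is regular, and at most a tenth of it is loose. So $\maj_z(a)$ is the same in $F$ as in $X$ for each fixed $z$ and each class $a$. In particular, pointing between fixed vertices is unchanged. Suppose a loose vertex of $X$ points to a fixed vertex $v$. Then $v$ is not normal, and since loose vertices are unmarked, at least $\kappa$ marked vertices point to $v$. These are all fixed. Hence no fixed vertex contributes less to $S(F)$ than to $S(X)$.

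Each of the $t$ chosen pieces contributes exactly $2e$ to $S(X)$, and $2e\le\ell^2<\kappa$. Call a loose vertex $z$ of $F$, in class $b$, \emph{flipped} if $\maj_z(a)\ne B(a,b)$ in $F$ for some class $a$ containing loose vertices. In that case the adjacency of $z$ differs from $B(a,b)$ on at least $(|a|-1)/2$ vertices of $a$. At most $|a|/10$ of these are loose. By Lemma~\ref{L:symmetric}, at most $|a|/4$ of the fixed ones have a majority on $b$ other than $B(a,b)$. The remainder, of which there are at least $|a|/10\ge\kappa$, point to $z$.

So a piece of $F$ with a flipped vertex contributes more than $2e$. A piece with no flipped vertex contributes at least $2e$, from its $e$ internal pairs that differ from $B$. Since $S(F)\le S(X)$, no vertex is flipped, and no loose vertex is pointed to from outside its piece. This says that $F$ is standard.
\end{proof}

The bound on the automorphisms of $G$ is used only in the next lemma.

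\begin{lem}\label{L:distinct}
If $F_\beta$ is isomorphic to $G$ or $H$, then $\beta$ has at least $t/2$ non-zero entries.
\end{lem}

\begin{proof}
Delete a loose vertex $v'$ from $F_\beta$. The result is a card of $G$, so we can add a vertex $v$ to obtain a graph $G'\cong G$. We first show that $U$ is a nearly optimal pinning of $G'$.

Its value has fallen by at most 1. A class size $s_i$ can increase only if $v$ lies in the class of $u_i$ at step $i$, and then only by 1. The new sizes at such steps are distinct and at least 2. So the cost has risen by at most $\sum_{s=2}^n\log(s/(s-1))=\log n$.

Pinning $v$ costs at most $1+\log n$. Since $(F_\beta,U)$ is optimal, Lemma~\ref{L:gain} shows that $|D(v)|=O(\log^2n)$ in $G'$.

Now consider the pieces that avoid $v'$ and $D(v)$. Adjacency between a vertex of such a piece and a given vertex outside it depends only on the class of the former. Hence the pieces of each type among them can be permuted arbitrarily by automorphisms of $G'$. If $\beta$ has $j$ non-zero entries, it follows that $G$ has at least $2^{t-j-O(\log^2n)}$ automorphisms. Thus $t-j=O(\sqrt n)$. By \eqref{E:m}, $t\ge\sqrt n\,y^{1/8}/9$, and so $j\ge t/2$.
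\end{proof}

We can now complete the argument.

\begin{proof}[Proof of Theorem~\ref{T:main}]
Let $\Omega$ be the set of induced embeddings of the fixed part of $X$ into $G$ or $H$, with their signs. For $\phi\in\Omega$ and a type $\tau$, let $f_\tau(\phi)$ be the number of induced embeddings of $\tau$ into the same graph that avoid $\phi(U)$ and give each vertex the neighbourhood in $\phi(U)$ prescribed by its label. This depends only on $\phi|_U$. There are at most $t\ell$ loose vertices, so Lemma~\ref{L:count} and \eqref{E:m} show that $f$ takes at most $2^{O(m\log y)}$ values.

If $\beta$ has the same content as $\alpha$, then $\Lambda(\beta)$ is the signed number of placements of a pattern on $n$ points. By Lemma~\ref{L:kelly} only the bijective placements matter. These are the isomorphisms from completions of $\beta$ to $G$ or $H$. By Lemma~\ref{L:standard}, $\Lambda(\beta)\ne0$ exactly when $F_\beta$ is isomorphic to $G$ or $H$. In particular $\Lambda(\alpha)\ne0$.

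Let $\beta$ be the first vector with the content of $\alpha$ for which $\Lambda(\beta)\ne0$. By Lemma~\ref{L:distinct}, there are at least $2^{t/2}$ vectors $\gamma$ with $0\le\gamma_\tau\le\beta_\tau$ for all $\tau$. Each has at most $t\ell$ vertices, spread over at most $3m$ classes, so these vectors have only $2^{O(m\log y)}$ different contents.

Let $\Gamma$ consist of those with the most common content. If $\gamma$ precedes $\gamma'$ in $\Gamma$, then $\beta+\gamma-\gamma'$ has the content of $\alpha$ and precedes $\beta$, so $\Lambda$ vanishes on it. By Lemma~\ref{L:rank}, $f$ takes at least $2^{t/2-O(m\log y)}$ values. Comparing the two bounds gives
\[my^{1/8}\le t=O(m\log y).\]
This is false, since $y\ge y_0$ by Corollary~\ref{C:large}. So no such graph $H$ exists, and the theorem holds with $K+1$ in place of $K$.
\end{proof}

We finish with the consequences mentioned at the start, and one more.

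\begin{cor}
Let $K\ge2$ be as in Theorem~\ref{T:main}. A graph on $n\ge3$ vertices is reconstructible in each of the following cases.
\begin{enumerate}
\item Its asymmetry is at least $K$.
\item It has at most $2^{\sqrt n}$ automorphisms and minimum degree $\delta$, and any two vertices have at most $\delta-K$ common neighbours.
\end{enumerate}
In particular, every asymmetric graph with no $4$-cycle and minimum degree greater than $K$ is reconstructible.
\end{cor}

\begin{proof}
If a pair of vertices is distinguished by $k$ vertices, then changing $k$ edges makes their transposition an automorphism. So a graph of asymmetry at least $K$ is $K$-separated, and it has no non-trivial automorphism. In the second case, every pair is distinguished by at least $2(K-1)\ge K$ vertices. Theorem~\ref{T:main} applies to both. In a graph with no 4-cycle, any two vertices have at most one common neighbour.
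\end{proof}

\end{document}
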